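# Exponential sums over real powers of integers: optimal mean values and a linear bound in Waring's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta$ be any real number that is not an integer. Using the recently proved height inequality of Vojta, we obtain the optimal estimate, up to a factor $N^\varepsilon$, for every even moment of exponential sums with frequencies $n^\theta$. For $\theta>1$, the asymptotic formula in Waring's problem with exponent $\theta$ follows, over the integers and over the primes, when the number of summands satisfies
$$s\geqslant 2\lceil\theta\rceil+1 .$$

**Table of contents**

1. Introduction
2. Uniform degeneracy of rational points
3. Counting by tangent vectors
4. Integer points on plane curves
5. Nearly integral values of a real power
6. Optimal mean values
7. Asymptotic formulas in the additive problems
8. Observations about sharpness

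## 1. Introduction

Let $\theta\in\mathbb R\setminus\mathbb Z$, let $k\geqslant1$ be an integer, and let $J_k(N,\delta)$ be the number of solutions in integers $n_i\in[N,2N]$ of
$$\big|n_1^\theta+\cdots+n_k^\theta-n_{k+1}^\theta-\cdots-n_{2k}^\theta\big|\leqslant\delta N^\theta .$$
For $\delta\leqslant1$, the diagonal solutions and the pigeonhole principle give $J_k(N,\delta)\gg N^k+\delta N^{2k}$. One expects a matching upper bound, up to a factor $N^\varepsilon$. This is the counterpart for real exponents of Hardy and Littlewood's mean value hypothesis in Waring's problem. We prove it for all $k$ and all non-integral $\theta$. Write $e(x)=e^{2\pi ix}$.

**Main Theorem 1.1.** *Let $\theta\in\mathbb R\setminus\mathbb Z$.*

**Firstly:** *for every integer $k\geqslant1$, all $N\geqslant1$, $T>0$, $\delta>0$, and all complex numbers $|a_n|\leqslant1$,*
$$\int_{-T}^{T}\Big|\sum_{N\leqslant n\leqslant2N}a_n\,e\big(t(n/N)^\theta\big)\Big|^{2k}dt\ \ll_{\theta,k,\varepsilon}\ N^\varepsilon\big(TN^k+N^{2k}\big),\tag{1}$$
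$$J_k(N,\delta)\ \ll_{\theta,k,\varepsilon}\ N^\varepsilon\big(N^k+\delta N^{2k}\big).\tag{2}$$

**Secondly:** *suppose that $\theta>1$ and $s\geqslant2\lceil\theta\rceil+1$. Let $\lambda(n)$ be either the constant $1$, or $\log n$ on primes and $0$ elsewhere. Put*
$$\mathfrak I(M)=\frac{\Gamma(1+1/\theta)^s}{\Gamma(s/\theta)}\,M^{s/\theta-1}.$$
*Then, for every fixed $\eta>0$, as $M\to\infty$,*
$$\sum_{|n_1^\theta+\cdots+n_s^\theta-M|<\eta}\lambda(n_1)\cdots\lambda(n_s)\sim2\eta\,\mathfrak I(M),\tag{3}$$
$$\sum_{\lfloor n_1^\theta\rfloor+\cdots+\lfloor n_s^\theta\rfloor=M}\lambda(n_1)\cdots\lambda(n_s)\sim\mathfrak I(M),\tag{4}$$
*where the $n_i$ are positive integers, and $M$ is an integer in (4).*

The second part follows from the first by the usual circle method.

Waring's problem with a non-integral exponent goes back to Segal [Se], who needed a number of summands exponential in $\theta$. Deshouillers [De] reduced the number required for the asymptotic formula to $O(\theta^3\log\theta)$, and Arkhipov and Zhitkov [AZ] to $O(\theta^2\log\theta)$. Using the optimal form of Vinogradov's mean value theorem [BDG, Wo], Poulias [Po] treated inequalities of degree $\theta>2$ in
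$$s\geqslant(\lfloor2\theta\rfloor+1)(\lfloor2\theta\rfloor+2)+1$$
variables. For the mere existence of prime solutions of the inequality, Piatetski-Shapiro [PS] needed $(4+o(1))\theta\log\theta$ summands. The case $k=2$ of (2) is a theorem of Robert and Sargos [RS]. To our knowledge, (2) was open in this generality for every $k\geqslant3$, and no bound linear in $\theta$ was known for all exponents in either additive problem.

Our proof has one deep external input.

**Theorem 1.2** (OpenAI [OAI]).

(a) *Let $X$ be a smooth projective geometrically irreducible variety over $\mathbb Q$, let $\mathcal A$ be an ample line bundle, and let $\varepsilon>0$. There is a closed subset $Z\subsetneq X$ such that*
$$h_{K_X}(x)\leqslant\varepsilon\,h_{\mathcal A}(x)+O(1)\qquad\big(x\in(X\setminus Z)(\mathbb Q)\big).$$

(b) *On a positive-dimensional variety of general type over a number field, the rational points are not Zariski dense.*

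These are Vojta's conjecture with empty divisor and the Bombieri–Lang conjecture. Alpöge and a collaborator have announced another proof; see the introduction of [GHX]. We use Theorem 1.2 as a black box. Since [OAI] is a very recent preprint, we stress that the Main Theorem depends on it.

For irrational $\theta$, the inequality defining $J_k$ is not algebraic. We therefore replace it, on small boxes, by Taylor polynomials. These have large coefficients which vary with $N$, so Theorem 1.2 must first be made uniform in families. Section 2 does this with fibre powers, following the idea of Caporaso, Harris and Mazur [CHM]; see also Ih [Ih]. The use of Vojta's inequality to keep rational points apart, and so to count them, goes back to McKinnon [McK].

Section 3 deduces that a smooth inequality has essentially no more solutions than its linearization.

**Theorem 1.3.** *Let $\Phi$ be a real $C^\infty$ function near $[1,2]^k$, let $A\geqslant0$, and put $\delta=N^{-A}$, where $N\geqslant2$. For $x\in\mathbb Z^k\cap[N,2N]^k$, set*
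$$R(x)=\#\big\{\xi\in\mathbb Z^k:\ \max|\xi_i|\leqslant N,\ \ |\nabla\Phi(x/N)\cdot\xi|\leqslant\delta N\big\}.$$
*Then, for every subset $\mathcal X\subset\mathbb Z^k\cap[N,2N]^k$,*
$$\#\big\{(x,y)\in\mathcal X^2:\ |\Phi(x/N)-\Phi(y/N)|\leqslant\delta\big\}\ \ll_{\Phi,A,\varepsilon}\ N^\varepsilon\sum_{x\in\mathcal X}R(x).$$

When $\Phi=\sum x_i^\theta$, Poisson summation reduces the right side to a problem in one variable, which is solved in Sections 4 and 5. Let $\|\cdot\|$ denote the distance to the nearest integer.

**Theorem 1.4.** *Let $\beta\in\mathbb R\setminus\mathbb Z$, $A\geqslant0$ and $N\geqslant2$. Uniformly for $2^{|\beta|+1}/N\leqslant|Y|\leqslant N^A$,*
$$E(Y):=\#\big\{m\in[N,2N]\text{ squarefree}:\ \|Y(m/N)^\beta\|\leqslant1/N\big\}\ \ll_{\beta,A,\varepsilon}\ N^\varepsilon .$$

As in the method of Bombieri and Pila [BP], we place the relevant lattice points on few algebraic curves. Only curves parametrized by polynomials can carry many of them. These are handled by a Wronskian, of the kind familiar from Davenport's inequality for $f^3-g^2$ [Da].

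Section 6 combines the two theorems and removes the restriction to squarefree integers. Section 7 derives the additive results.

Throughout, $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $\varepsilon$ and on fixed exponents, degrees and dimensions, but never on $N$, $B$, $T$ or $Y$. We may assume that $N$ and $B$ are large.

## 2. Uniform degeneracy of rational points

### 2.1. Heights of tangent spaces

For $z\in\mathbb Q^r$, let $H(z)$ be the largest absolute value of a numerator or denominator of its coordinates. For each place $v$ of $\mathbb Q$, put
$$\rho_{j,v}=\max(1,|z_j|_v)^{-2}.$$
This is the length of $\partial/\partial z_j$ in the standard adelic metric on the tangent bundle of $(\mathbb P^1)^r$. If $W\subset\mathbb Q^r$ is a nonzero subspace with Plücker coordinates $(p_I)$, define
$$H_z(W)=\prod_v\ \max_I\Big(|p_I|_v\prod_{j\in I}\rho_{j,v}\Big).$$
By the product formula, this does not depend on the scaling of $(p_I)$.

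### 2.2. Fibre powers

**Theorem 2.1.** *Given $r$, $D$ and $\kappa>0$, there exist $D'$ and $B_0$ with the following property. Let $V\subset\mathbb A^r$ be a geometrically irreducible closed subvariety over $\mathbb Q$, of positive dimension and degree at most $D$. For $B\geqslant B_0$, let $S$ be the set of smooth points $z\in V(\mathbb Q)$ with*
$$H(z)\leqslant B,\qquad H_z(T_zV)\geqslant B^\kappa .$$
*Then some polynomial of degree at most $D'$ vanishes on $S$ but not identically on $V$.*

*Proof.* Suppose not. For each integer $\nu\geqslant D$, there are then $B_\nu\geqslant\nu$, $V_\nu$ and $S_\nu$ as above such that
$$\text{every polynomial of degree}\leqslant\nu\text{ that vanishes on }S_\nu\text{ vanishes on }V_\nu.\tag{5}$$
As $S_\nu$ consists of rational points, it does not matter whether the coefficients in (5) are rational or complex.

*The family.* A variety of degree at most $D$ is the common zero set of polynomials of degree at most $D$. By (5), these polynomials are the solutions of a linear system given by points of $S_\nu$. Cramer's rule provides a spanning set with integer coefficients of size $B_\nu^{O(1)}$. Record these coefficients as a point $b_\nu$ of a fixed affine space.

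Choose a minimal closed subset $\mathcal T$ over $\mathbb Q$ containing $b_\nu$ for infinitely many $\nu$, and keep only these indices. Each proper closed subset of $\mathcal T$ then contains $b_\nu$ for only finitely many $\nu$. In particular, $\mathcal T$ is geometrically irreducible.

Let $\mathcal V\subset\mathcal T\times\mathbb A^r$ be the universal zero set, with its reduced structure. By constructibility and generic flatness, we may shrink $\mathcal T$ so that it is smooth and $\mathcal V\to\mathcal T$ is flat, with geometrically integral fibres of a fixed dimension $n\geqslant1$. For large $\nu$, the fibre over $b_\nu$ is $V_\nu$.

Fix a smooth projective compactification $\overline{\mathcal T}$. A morphism from a locally closed subset of affine space to projective space is given by finitely many polynomial formulas. Hence
$$|h_{K_{\overline{\mathcal T}}}(b_\nu)|\leqslant C_1\log B_\nu .$$
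Now choose an integer $\mu$ with $\mu\kappa\geqslant C_1+2$.

Let $X^\circ$ be the $\mu$-fold fibre power of the smooth locus of $\mathcal V\to\mathcal T$. It is smooth and geometrically irreducible. Resolving the singularities of its closure in $\overline{\mathcal T}\times((\mathbb P^1)^r)^\mu$ gives a smooth projective variety $X\supset X^\circ$ that maps to each factor.

*A lower bound for the canonical height.* Take the top exterior power of the differential of this map, and project to one direct summand. With pullbacks understood, we get a morphism of vector bundles on $X$:
$$K_X^{-1}\longrightarrow K_{\overline{\mathcal T}}^{-1}\otimes\bigotimes_{i=1}^\mu\Lambda^nT_{(\mathbb P^1)^r}.$$
Let $x=(b_\nu,z^1,\dots,z^\mu)$, with all $z^i\in S_\nu$. A basis of $T_xX$ consists of bases of the spaces $T_{z^i}V_\nu$ together with lifts of a basis of $T_{b_\nu}\mathcal T$. Its exterior product $\sigma$ maps to
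$$\pm\,\sigma_0\otimes p^1\otimes\cdots\otimes p^\mu,$$
where $\sigma_0\neq0$ and $p^i$ is a Plücker vector of $T_{z^i}V_\nu$.

For fixed adelic metrics, a morphism of bundles on a projective variety has bounded norm at each place, and norm at most $1$ at almost every place. Moreover, $h_{K_X}(x)=\sum_v\log\|\sigma\|_v+O(1)$. Consequently,
$$h_{K_X}(x)\geqslant h_{K_{\overline{\mathcal T}}}(b_\nu)+\sum_{i=1}^\mu\log H_{z^i}(T_{z^i}V_\nu)-O(1)\geqslant2\log B_\nu-O(1).$$

*The contradiction.* For a fixed ample bundle $\mathcal A$ on $X$, we also have $h_{\mathcal A}(x)\leqslant C_2\log B_\nu$. Apply Theorem 1.2(a) with $\varepsilon=1/C_2$. For large $\nu$, all the points $x$ above lie in one closed subset $Z\subsetneq X$.

Choose a polynomial $F(b,z^1,\dots,z^\mu)$ vanishing on $Z\cap X^\circ$ but not on $X^\circ$. The image of $X^\circ\cap\{F\neq0\}$ contains a nonempty open subset of $\mathcal T$. Thus, for large $\nu$, the polynomial $F(b_\nu,\cdot)$ does not vanish identically on $V_\nu^\mu$. It does vanish on $S_\nu^\mu$. Once $\nu\geqslant\deg F$, applying (5) to each of the $\mu$ variables in turn gives a contradiction. $\square$

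### 2.3. Rigid points

Let $V\subset\mathbb A^r_{\mathbb C}$ be a variety. Call $z\in V\cap\mathbb Q^r$ *$L$-rigid* if the Zariski tangent space $T_zV$ contains no nonzero rational vector $\xi$ satisfying
$$\rho_{j,p}|\xi_j|_p\leqslant1\ \text{ for all }j\text{ and all primes }p,\qquad\rho_{j,\infty}|\xi_j|\leqslant L\ \text{ for all }j.\tag{6}$$
In (6), an integral coordinate $z_j$ forces $\xi_j\in\mathbb Z$, and a bounded coordinate $z_j$ forces $\xi_j\ll L$.

**Corollary 2.2.** *An irreducible variety $V\subset\mathbb A^r_{\mathbb C}$ of degree at most $D$ has $O_{r,D,\kappa}(1)$ points that are $B^\kappa$-rigid and have height at most $B$.*

*Proof.* A rigid point remains rigid on any subvariety containing it. By Bézout's theorem and induction on $\dim V$, it suffices, when $\dim V\geqslant1$, to place the points in a hypersurface of bounded degree not containing $V$.

If all polynomials of degree at most $D$ vanishing on $V\cap\mathbb Q^r$ vanish on $V$, then they cut out $V$, and $V$ is defined over $\mathbb Q$. Otherwise we already have the required hypersurface. So assume that $V$ is defined over $\mathbb Q$. Its singular locus lies in a hypersurface of bounded degree not containing $V$.

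At a smooth point $z$, the conditions at the primes in (6) define a lattice in $T_zV$. Its covolume for the norm $(\sum\rho_{j,\infty}^2\xi_j^2)^{1/2}$ is comparable to $H_z(T_zV)$, since for a basis of this lattice all the finite factors of $H_z$ equal $1$. If $z$ is $B^\kappa$-rigid, Minkowski's theorem gives $H_z(T_zV)\gg B^\kappa$. Theorem 2.1, applied with $\kappa/2$, finishes the proof. $\square$

## 3. Counting by tangent vectors

### 3.1. A single level set

We keep the notation of Theorem 1.3. The idea is to make most points rigid by imposing one random congruence.

**Lemma 3.1.** *Uniformly for $c\in\mathbb R$ and $1\leqslant R\leqslant2(3N)^k$, the set*
$$S=\{x\in\mathbb Z^k\cap[N,2N]^k:\ |\Phi(x/N)-c|\leqslant\delta,\ \ R(x)\leqslant R\}$$
*has $O(N^\varepsilon R)$ elements.*

*Proof.* We may assume that $c=O(1)$. Put $\Psi(x)=(\Phi(x/N)-c)/\delta$. Fix a small $\kappa>0$, and cut $[N,2N]^k$ into $O(N^{k\kappa})$ cubes of side at most $N^{1-\kappa}$.

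On one cube, take the Taylor polynomial of $\Psi$ of a fixed degree at least $(A+1)/\kappa$, and round its coefficients. This gives $P\in\mathbb Q[x]$, of bounded degree and with coefficients of height $N^{O(1)}$, such that on the cube
$$|P-\Psi|\leqslant1,\qquad|\partial_iP-\partial_i\Psi|\leqslant1/N.\tag{7}$$

The number $R(x)$ counts the integer points in the symmetric convex body
$$\mathcal B_x=\{\xi\in\mathbb R^k:\ \max|\xi_i|\leqslant N,\ |\nabla\Psi(x)\cdot\xi|\leqslant1\}.$$
The dilate $N^{2\kappa}\mathcal B_x$ is covered by at most $(4N^{2\kappa}+1)^k$ translates of $\frac12\mathcal B_x$, each containing at most $R(x)$ integer points. For $x\in S$, this dilate therefore has at most
$$R'=(4N^{2\kappa}+1)^kR$$
integer points.

Choose a prime $q\in[2R',4R']$. No nonzero integer vector $\xi$ in the dilate is divisible by $q$, since otherwise the dilate would contain the $q$ integer vectors $j\xi/q$ with $1\leqslant j\leqslant q$.

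For $a\in\{0,\dots,q-1\}^k$, call $x\in S$ *good* if $q\nmid a\cdot\xi$ for every nonzero integer vector $\xi\in N^{2\kappa}\mathcal B_x$. For a uniformly random $a$, each $x$ is good with probability at least $1-R'/q\geqslant\frac12$. Fix $a$ so that at least half the points of $S$ in our cube are good.

Sort the good points by the residue $a_0\in\{0,\dots,q-1\}$ of $a\cdot x$. For one residue, put $N_0=\lceil N\rceil$ and embed $\mathbb A^k$ by
$$z(x)=\Big(x,\ \frac{a\cdot x-a_0}{q},\ \frac{x}{N_0},\ P(x)\Big).$$
The image has bounded degree. At our points, $z(x)$ has height $N^{O(1)}$, its first $k+1$ coordinates are integers, and its other coordinates have absolute value at most $2$.

Suppose that a rational tangent vector $dz(\xi)$ satisfies (6) with $L=N^\kappa$. Then
$$\xi\in\mathbb Z^k,\qquad q\mid a\cdot\xi,\qquad|\xi_i|\leqslant4N^\kappa N_0,\qquad|\nabla P(x)\cdot\xi|\leqslant4N^\kappa .$$
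By (7), $\xi\in N^{2\kappa}\mathcal B_x$. Since $x$ is good, $\xi=0$. Hence $z(x)$ is $N^\kappa$-rigid.

Corollary 2.2, with $B$ a fixed power of $N$, bounds the number of good points of each residue by $O(1)$. Summing over residues and cubes gives $|S|\ll N^{k\kappa}q\ll N^{3k\kappa}R$. $\square$

### 3.2. Proof of Theorem 1.3

Partition $\mathbb R$ into half-open intervals $I$ of length $\delta$. For $R=1,2,4,\dots$, let $\mathcal X_{I,R}$ consist of the $x\in\mathcal X$ with $\Phi(x/N)\in I$ and $R/2<R(x)\leqslant R$. Only $O(\log N)$ values of $R$ occur.

The two values of $\Phi$ in a counted pair lie in the same interval or in adjacent ones. By Cauchy–Schwarz and Lemma 3.1, the number of pairs is therefore at most
$$3\sum_I\Big(\sum_R|\mathcal X_{I,R}|\Big)^2\ll\log N\sum_{I,R}|\mathcal X_{I,R}|^2\ll N^\varepsilon\sum_{I,R}R\,|\mathcal X_{I,R}|\ll N^\varepsilon\sum_{x\in\mathcal X}R(x).\qquad\square$$

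## 4. Integer points on plane curves

### 4.1. Curves of genus one

The standard facts about elliptic curves used here can be found in [Si].

**Lemma 4.1.** *An elliptic curve $y^2=x^3+ax+b$, with integers $|a|,|b|\leqslant B$, has $O(B^\varepsilon)$ rational points of height at most $B$.*

*Proof.* Pass to the reduced minimal equation
$$\mathcal E:\ y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad|a_1|,|a_2|,|a_3|\leqslant1.$$
Its coefficients, its discriminant $\Delta$ and the heights of our points are $B^{O(1)}$. The points with nonsingular reduction at every prime form a subgroup $\mathcal E_0(\mathbb Q)$. By the Kodaira–Néron theorem, its index is at most
$$\prod_{p\mid\Delta}\max(4,v_p(\Delta))\ll B^\varepsilon .$$

Put $\omega=dx/(2y+a_1x+a_3)$ and $\Lambda=\max(1,|a_4|^{1/4},|a_6|^{1/6})$. Write $(2y+a_1x+a_3)^2=f(x)$. The roots of the cubic $f$ are $O(\Lambda^2)$. Their sum is bounded, so their largest mutual distance is $\gg\Lambda^2$. Their smallest mutual distance is at least $B^{-O(1)}$, because $|\Delta|\geqslant1$. Rescaling $x$ by $\Lambda^2$ gives
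$$\int_{\mathcal E(\mathbb R)}|\omega|\leqslant2\int_{\mathbb R}|f(x)|^{-1/2}\,dx\ll\Lambda^{-1}\log B .$$

Fix $\kappa>0$ and a large absolute constant $C$. The set $U=\{O\}\cup\{x\geqslant C\Lambda^2B^{2\kappa}\}$ is an arc centred at $O$, of $|\omega|$-length $\gg\Lambda^{-1}B^{-\kappa}$. On it, the function $t=x/y$ satisfies $|t|\leqslant B^{-\kappa}$ and $|dt|\asymp|\omega|$.

Cut $\mathcal E(\mathbb R)$ into $O(B^\kappa\log B)$ arcs, each at most half as long as $U$. Sort our points by arc and by coset of $\mathcal E_0(\mathbb Q)$. In each class, subtract one point from all the others. We obtain points of $\mathcal E_0(\mathbb Q)\cap U$, different from $O$, of height $B^{O(1)}$. It suffices to show that there are $O(1)$ such points.

Embed the open subset $y\neq0$ of the affine curve by $z=(x,y,t,\lfloor B^\kappa\rfloor t)$. Let $\xi\neq0$ be a rational tangent vector at one of these points.

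* If the point is $p$-integral, its nonsingular reduction gives $\max(|dx(\xi)|_p,|dy(\xi)|_p)=|\omega(\xi)|_p$.
* Otherwise, the point lies in the formal group at $p$. Then $t\in p\mathbb Z_p$ and $|dt(\xi)|_p=|\omega(\xi)|_p$.
* At the real place, the last coordinate is bounded by $1$, and its derivative along $\xi$ has size $\gg B^\kappa|\omega(\xi)|$.

The product formula gives $H_z(\mathbb Q\xi)\gg B^\kappa$. Theorem 2.1, with $B$ replaced by a fixed power of $B$, and Bézout's theorem now give the bound $O(1)$. $\square$

### 4.2. Covering by polynomial curves

**Proposition 4.2.** *Let $C\subset\mathbb A^2_{\mathbb C}$ be an irreducible curve of degree $d$. Then $C\cap\mathbb Z^2\cap[-B,B]^2$ is covered by $O_{d,\varepsilon}(B^\varepsilon)$ sets $\gamma(\mathbb Z)$, where each $\gamma$ is a pair of integer-valued polynomials of degree at most $d$, possibly constant.*

*Proof.* We may assume that there are more than $d^2$ points. By Bézout's theorem, they determine the equation of $C$ up to a scalar. So $C$ has an integral equation with coefficients of size $B^{O(1)}$. Also, one of the points is smooth.

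If the geometric genus is at least $2$, then $C$ has $O_d(1)$ rational points. Indeed, [CHM, Theorem 1.1] deduces from Theorem 1.2(b) that the number of rational points on a smooth curve of genus $g\geqslant2$ over $\mathbb Q$ is bounded in terms of $g$ alone.

In genus $0$ or $1$, the smooth rational point yields a birational map over $\mathbb Q$ to $\mathbb P^1$ or to a Weierstrass cubic. The target, the map and its inverse can be written with bounded degrees and with coefficients of height $B^{O(1)}$. To see this, consider the variety of pairs consisting of an irreducible equation and a smooth point. Construct the maps at its generic points, spread them out, and apply Noetherian induction. Finitely many rational formulas then cover all cases.

In genus $1$, we clear denominators and apply Lemma 4.1.

In genus $0$, all but $O(1)$ of our points have the form
$$\Big(\frac{F_1(u,v)}{F_0(u,v)},\ \frac{F_2(u,v)}{F_0(u,v)}\Big),$$
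with coprime integers $u,v$ of size $B^{O(1)}$. Here the $F_i$ are integral binary forms of degree $d$, with no common zero and with coefficients of size $B^{O(1)}$. By elimination, the greatest common divisor of their values divides a fixed nonzero integer $\mathfrak r=B^{O(1)}$. At an integer point, therefore, $F_0(u,v)\mid\mathfrak r$.

*Suppose that $F_0$ has two distinct roots.* Over its splitting field, write $cF_0=\ell_1\cdots\ell_d$. We may take $c$ to be a nonzero integer and the coefficients of the linear forms $\ell_i$ to be algebraic integers, all with conjugates of size $B^{O(1)}$. Each $\ell_i(u,v)$ divides $c\mathfrak r$, so there are $O(B^\varepsilon)$ possibilities for the ideal it generates.

Each ideal has $(\log B)^{O(1)}$ generators of this size. Indeed, two generators whose logarithmic embeddings lie in the same unit cube differ by a unit of bounded degree and bounded height, and there are $O(1)$ such units. Since two independent forms $\ell_i$ determine $(u,v)$, there are $O(B^\varepsilon)$ points.

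*Suppose that $F_0$ has only one root.* This root is rational, so we may choose the parameter to have $F_0=cv^d$. Then $v\mid\mathfrak r$, leaving $O(B^\varepsilon)$ choices for $v$. For each choice, the point is $(G_1(u)/q,\,G_2(u)/q)$, where $G_i\in\mathbb Z[u]$ and $q=B^{O(1)}$ is a nonzero integer.

For $p\mid q$, the set $\{|G_i|_p\leqslant|q|_p\}$ in $\mathbb C_p$ is either all of $\mathbb C_p$ or a union of at most $d$ discs of positive radius. Hence the $u\in\mathbb Z_p$ for which both coordinates are $p$-integral form at most $d^2$ residue classes, to moduli that are powers of $p$. By the Chinese remainder theorem, the admissible integers $u$ form at most $\prod_{p\mid q}d^2\ll B^\varepsilon$ arithmetic progressions. Parametrizing each progression by $\mathbb Z$ gives the required pairs $\gamma$. $\square$

## 5. Nearly integral values of a real power

We now prove Theorem 1.4. Put $g(m)=Y(m/N)^\beta$. To each counted $m$, attach an integer $w$ with $|w-g(m)|\leqslant1/N$. The lower bound on $|Y|$ gives $|g(m)|\geqslant2/N$, so $w\neq0$.

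### 5.1. Reduction to polynomial curves

Fix a small $\kappa>0$. Cover $[N,2N]$ by $O(N^\kappa)$ intervals $[m_0,m_0+L]$, where $m_0\in\mathbb Z$ and $L=\lceil N^{1-\kappa}\rceil$. On each interval, Taylor's formula gives $P\in\mathbb Q[m]$, of bounded degree and with coefficients of height $N^{O(1)}$, such that $|P-g|\leqslant1/N$.

With $N_0=\lceil N\rceil$, embed the plane by
$$z(m,w)=\Big(m,\ w,\ \frac{m-m_0}{L},\ N_0\big(w-P(m)\big)\Big).$$
At our points, the first two coordinates are integers and the last two are bounded. The tangent plane $W$ has Plücker coordinates $p_{12}=1$ and $p_{34}=N_0/L$. Using $p_{12}$ at the primes and $p_{34}$ at the real place, we get
$$H_z(W)\gg N^\kappa .$$
By Theorem 2.1, the points $(m,w)$ over this interval lie on a plane curve of bounded degree.

Apply Proposition 4.2 to its components. Altogether, our points are covered by $O(N^{\kappa+\varepsilon})$ sets
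$$\{(m(u),w(u)):u\in\mathbb Z\},$$
where $m(u)$ and $w(u)$ are integer-valued polynomials of degree at most some $d=O(1)$. It remains to show that each such set contributes $O(1)$ values of $m$.

### 5.2. The Wronskian

We may assume that $m(u)$ has degree $d_1\geqslant1$ and that $w(u)$ is nonzero, of degree $d_2\geqslant0$. Their coefficients lie in $\frac1{d!}\mathbb Z$. Consider
$$Q=m\,w'-\beta\,m'\,w\in\mathbb R[u].$$
Its coefficient of $u^{d_1+d_2-1}$ is $d_2-\beta d_1$ times the product of the leading coefficients of $m$ and $w$.

If $d_2\neq\beta d_1$, this coefficient has size $\gg1$, because only finitely many pairs $(d_1,d_2)$ occur. If $d_2=\beta d_1$, then all coefficients of $Q$ are rational with bounded denominators. Thus either $Q=0$ and $\beta$ is rational, or the leading coefficient of $Q$ has size $\gg1$.

*Suppose that $Q=0$.* Write $\beta=a/b$ in lowest terms, so that $b\geqslant2$. Then $w^b/m^a$ is a nonzero constant. For two of our points, it follows that $b$ divides $v_p(m_1)-v_p(m_2)$ for every prime $p$. Since $m_1$ and $m_2$ are positive and squarefree, $m_1=m_2$.

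*Suppose that $Q\neq0$.* The set $\{u\in\mathbb R:N\leqslant m(u)\leqslant2N\}$ is a union of $O(1)$ closed intervals on which $Q$ does not change sign. On this set,
$$h(u)=w(u)\big(m(u)/N\big)^{-\beta}\qquad\text{satisfies}\qquad h'(u)=\frac{Q(u)}{m(u)}\big(m(u)/N\big)^{-\beta}.$$
At the parameters of our points, $h(u)=Y+O(1/N)$. If two such parameters $u_1<u_2$ lie in the same interval, then
$$(u_2-u_1)^{1+\deg Q}\ll\int_{u_1}^{u_2}|Q(u)|\,du\ll N\,|h(u_2)-h(u_1)|\ll1 .$$
The first inequality uses the lower bound on the leading coefficient. As the parameters are integers, there are $O(1)$ of them.

Since $\kappa$ is arbitrary, Theorem 1.4 follows. $\square$

## 6. Optimal mean values

We use the kernel $K(x)=(\sin(\pi x/2)/x)^2$. It is nonnegative, and $K\geqslant1$ on $[-1,1]$. Its Fourier transform $\widehat K$ is nonnegative, bounded and supported in $[-\frac12,\frac12]$.

### 6.1. Synthesis for squarefree integers

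Apply Theorem 1.3 with $\Phi(x)=x_1^\theta+\cdots+x_k^\theta$ and $\delta=N^{-k}$. Take for $\mathcal X$ the set of $k$-tuples of squarefree integers in $[N,2N]$. Put $\beta=\theta-1$ and $Y_0=|\theta|N^{k-1}$. Fourier inversion gives
$$\begin{aligned}R(x)&\leqslant\sum_{\xi\in\mathbb Z^k}K\Big(Y_0\sum_i(x_i/N)^\beta\xi_i\Big)\prod_iK(\xi_i/N)\\&=\frac1{Y_0}\int\widehat K(Y/Y_0)\prod_i\Big(\sum_{\xi\in\mathbb Z}K(\xi/N)\,e\big(Y(x_i/N)^\beta\xi\big)\Big)dY .\end{aligned}$$
By Poisson summation,
$$\sum_{\xi\in\mathbb Z}K(\xi/N)e(\alpha\xi)=N\sum_{w\in\mathbb Z}\widehat K\big(N(w-\alpha)\big).$$
This is $O(N)$, and it vanishes unless $\|\alpha\|\leqslant1/N$. Summing over $x\in\mathcal X$, we obtain
$$\sum_{x\in\mathcal X}R(x)\ll N\int_{|Y|\leqslant Y_0}E(Y)^k\,dY .$$
For $|Y|<2^{|\beta|+1}/N$, use the trivial bound $E(Y)\ll N$. Elsewhere, use Theorem 1.4. Both ranges contribute $O(N^{k+\varepsilon})$ to the right side. Theorem 1.3 therefore gives
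$$\#\{(x,y)\in\mathcal X^2:\ |\Phi(x/N)-\Phi(y/N)|\leqslant N^{-k}\}\ll N^{k+\varepsilon}.\tag{8}$$

Suppose now that $(a_n)$ is supported on squarefree integers. Majorize the indicator of $[-N^k,N^k]$ by $K(t/N^k)$ and expand the $2k$-th power. By (8), this proves (1) for $T=N^k$.

A translation in $t$ only changes the arguments of the $a_n$. Covering $[-T,T]$ by $O(1+T/N^k)$ translates proves (1) for every $T$. For $\frac12\leqslant N\leqslant2$, the estimate is trivial.

### 6.2. Removal of the squarefree condition

Write each $n$ uniquely as $mu^2$ with $m$ squarefree, and put $N_u=N/u^2$. Then $m\in[N_u,2N_u]$ and $(n/N)^\theta=(m/N_u)^\theta$. By Minkowski's inequality and §6.1, the $L^{2k}([-T,T])$ norm of the sum in (1) is
$$\ll N^\varepsilon\sum_{u\leqslant\sqrt{2N}}\Big(T^{1/2k}\,\frac{N^{1/2}}{u}+\frac N{u^2}\Big)\ll N^{2\varepsilon}\big(T^{1/2k}N^{1/2}+N\big).$$
This proves (1).

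Finally, majorizing the indicator of $[-\delta,\delta]$ by $K(\cdot/\delta)$ gives
$$J_k(N,\delta)\ll\delta\int_{|t|\leqslant1/\delta}\Big|\sum_{N\leqslant n\leqslant2N}e\big(t(n/N)^\theta\big)\Big|^{2k}dt,$$
and (2) follows. $\square$

## 7. Asymptotic formulas in the additive problems

Let $\theta>1$, $k=\lceil\theta\rceil$ and $s\geqslant2k+1$. Put $P=(2M)^{1/\theta}$, $\mathcal L=\log P$, and
$$S(\alpha)=\sum_{n\leqslant P}\lambda(n)e(\alpha n^\theta),\qquad S^\flat(\alpha)=\sum_{n\leqslant P}\lambda(n)e(\alpha\lfloor n^\theta\rfloor).$$
Split these sums into dyadic blocks. To $S$, apply (1) with $T\asymp N^\theta$. To $S^\flat$, apply orthogonality and (2) with $\delta=kN^{-\theta}$. Since $k\geqslant\theta$, we get, for each fixed $c>0$,
$$\int_{-c}^{c}|S|^{2k}\,d\alpha+\int_0^1|S^\flat|^{2k}\,d\alpha\ll P^{2k-\theta+\varepsilon}.\tag{9}$$

### 7.1. Pointwise bounds

Any power saving will suffice. For each $b>0$, the Kusmin–Landau and van der Corput derivative tests [IK, Chapter 8] give some $\sigma>0$ such that
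$$\sum_{n\in I}e\big(F(n/N)^\theta\big)\ll N\big(|F|^{-1}+N^{-\sigma}\big)\qquad(0<|F|\leqslant N^b)$$
for all intervals $I\subset[N,2N]$. All the derivative tests apply because $\theta\notin\mathbb Z$.

Insert this into Vaughan's identity [IK, Chapter 13], with both parameters equal to $N^{1/3}$. It applies directly to the type I sums. In a type II sum, Cauchy–Schwarz produces phases of the same shape, with amplitude $\asymp|F||n_1-n_2|/n_1$. For either choice of $\lambda$, and after decreasing $\sigma$, the result is
$$\sum_{n\in I}\lambda(n)e\big(F(n/N)^\theta\big)\ll N(\log N)^{C}\big(|F|^{-1/2}+N^{-\sigma}\big).$$

Put $\gamma=\min(1/2,1/\theta)$. Combine this estimate with the trivial one on each dyadic block, and treat $n\leqslant P^{1/2}$ trivially. With new constants $C$ and $0<\sigma\leqslant\gamma/4$, we get
$$S(\alpha)\ll P\mathcal L^C\big((|\alpha|P^\theta)^{-\gamma}+P^{-\sigma}\big)\qquad(0<|\alpha|\leqslant P).\tag{10}$$

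### 7.2. Minor arcs

Put $\alpha_0=P^{\sigma/\gamma-\theta}$. By (10), $S(\alpha)\ll P^{1-\sigma}\mathcal L^C$ for $\alpha_0\leqslant|\alpha|\leqslant P$.

For $\alpha_0\leqslant|\alpha|\leqslant\frac12$, write $e(\alpha\lfloor y\rfloor)=e(\alpha y)e(-\alpha\{y\})$. Replace the last factor by its Fejér mean of degree $H=\lceil P^{\sigma/2}\rceil$. The error is $O(H^{-1/2})$ when $\|y\|\geqslant H^{-1/2}$, and $O(1)$ otherwise.

By the Erdős–Turán inequality and (10) with $\lambda=1$, only $O(PH^{-1/2})$ integers $n\leqslant P$ have $\|n^\theta\|<H^{-1/2}$. Hence
$$S^\flat(\alpha)\ll\sum_{|h|\leqslant H}|S(\alpha+h)|+P\mathcal LH^{-1/2}\ll P^{1-\sigma/5}.$$

Since $s>2k$, these bounds and (9) give
$$\int_{\alpha_0\leqslant|\alpha|\leqslant c}|S|^s\,d\alpha+\int_{\alpha_0\leqslant|\alpha|\leqslant1/2}|S^\flat|^s\,d\alpha=o(P^{s-\theta}).\tag{11}$$

### 7.3. The major arc

For $|\alpha|\leqslant\alpha_0$, we have $S^\flat-S\ll\alpha_0P\ll P^{1/4}$. Replacing $S^\flat$ by $S$ on this arc therefore changes the integral of the $s$-th power by $O(P^{s-\theta-1/2})$.

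As $s\gamma>1$, (10) shows that the range $\mathcal L^{C'}P^{-\theta}\leqslant|\alpha|\leqslant\alpha_0$ contributes $o(P^{s-\theta})$ when $C'$ is large. On the remaining range, partial summation, with the prime number theorem in the prime case, gives
$$S(\alpha)=v(\alpha)+O(P\mathcal L^{-C''}),\qquad v(\alpha)=\int_0^Pe(\alpha x^\theta)\,dx,$$
for every fixed $C''$.

We have $v(\alpha)\ll P(1+|\alpha|P^\theta)^{-1/\theta}$. Fourier inversion and Dirichlet's integral give
$$\int_{\mathbb R}v(\alpha)^se(-\alpha M)\,d\alpha=\mathfrak I(M)\asymp P^{s-\theta}.$$
Together with (11), this proves $\int_{-1/2}^{1/2}S^\flat(\alpha)^se(-\alpha M)\,d\alpha\sim\mathfrak I(M)$, which is (4).

Likewise, let $G$ be a fixed continuous integrable function whose Fourier transform has compact support. The same estimates give
$$\sum_{n_1,\dots,n_s\leqslant P}\lambda(n_1)\cdots\lambda(n_s)\,G\Big(\sum_in_i^\theta-M\Big)=\big(\widehat G(0)+o(1)\big)\mathfrak I(M).$$
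The Beurling–Selberg majorants and minorants of the indicator of $(-\eta,\eta)$ are such functions, with integrals arbitrarily close to $2\eta$. This proves (3) and completes the proof of the Main Theorem. $\square$

## 8. Observations about sharpness

### 8.1. The mean values

The lower bound in the introduction shows that neither term of (2) can be reduced by a power of $N$. The hypothesis $\theta\notin\mathbb Z$ cannot simply be dropped: for a positive integer $\theta<k$, there are $\gg N^{2k-\theta}$ exact solutions.

The squarefree condition in Theorem 1.4 is also needed in general. For $\beta=\frac12$ and $Y=\sqrt N$, every square in $[N,2N]$ satisfies the inequality.

### 8.2. What remains open

Sums of $s$ powers take only $O(M^{s/\theta})$ values up to $M$. So $s\geqslant\theta$ is necessary in both additive problems, and our bound has the optimal order of magnitude. We do not prove the asymptotic formulas for $\theta<s\leqslant2\lceil\theta\rceil$. Because the proof of Theorem 2.1 is by contradiction, it also gives no computable values for the implied constants.
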